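\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lr}{\mathcal{L}_{\mathrm{ring}}}
\newcommand{\No}{\mathrm{N}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\hd}{\operatorname{hd}}
\newcommand{\tl}{\operatorname{tl}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\alg}{\mathrm{alg}}

\title{Henselianity in one sentence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask when a single sentence of the language of rings can force a field to be henselian. We construct a henselian local domain, not a field, whose fraction field has a finitely axiomatizable complete theory. Equivalently, there is a finitely axiomatizable large field. For henselian valuations the answer depends on the characteristic: one sentence can force such a valuation to exist in every positive characteristic, but never in characteristic zero.
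\end{abstract}
\maketitle

\section{Introduction}

Hensel's Lemma is an infinite scheme of axioms, and it mentions a valuation which the language $\Lr$ of rings may not see. Call a field \emph{henselian} if it carries a nontrivial henselian valuation, and \emph{$t$-henselian} if it is elementarily equivalent to such a field. Prestel and Ziegler \cite{PZ} showed that these notions differ. Anscombe and Jahnke \cite{AJ} studied the fields whose \emph{complete theory} implies henselianity, and in characteristic zero determined how this relates to definable valuations. We ask what can be implied by \emph{one sentence}.

The question makes sense for valuation rings and, more generally, for henselian local domains. The first-order counterpart of the latter is largeness (Fact \ref{fact:large}). So we consider the following properties of a field $K$:
\begin{enumerate}
\item[\bf(eh)] all fields elementarily equivalent to $K$ are henselian,
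\item[\bf(fh)] some sentence true in $K$ has only henselian fields as models,
\item[\bf(fl)] some sentence true in $K$ has only large fields as models, and
\item[\bf(fa)] the complete $\Lr$-theory of $K$ is finitely axiomatizable.
\end{enumerate}
The evident implications are
\[
\begin{array}{ccccc}
&&\textbf{(fh)}&\Longrightarrow&\textbf{(eh)}\\
&&\Downarrow&&\Downarrow\\
\text{large and }\textbf{(fa)}&\Longrightarrow&\textbf{(fl)}&\Longrightarrow&\text{large.}
\end{array}
\]
The results recalled in \S\ref{sub:known} suggest that no field has {\bf(fh)} and that no large field has {\bf(fa)}. Both expectations are wrong.

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item[(A)] There is a henselian local domain of characteristic zero, not a field, whose fraction field $K$ has {\bf(fa)}. The field $K$ is large and decidable, and all its proper finite extensions are PAC.
\item[(B)] For every prime $p$, some field of characteristic $p$ has {\bf(fh)}.
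\item[(C)] No sentence which holds in a field of characteristic zero has only $t$-henselian models. Hence no field of characteristic zero has {\bf(fh)}, and the domain in (A) cannot be a valuation ring.
\end{enumerate}
\end{theorem}

Part (A) is the main result. The sentence in (B) is not claimed to be complete, and we do not decide whether a henselian field of positive characteristic can have {\bf(fa)}. Nor do we decide whether {\bf(eh)} yields a $\emptyset$-definable henselian valuation in positive characteristic, which would complete the picture of \cite{AJ}.

To prove (A), we define a function $\Lambda$ in the field and use it to run a machine which checks infinitely many axioms. Largeness obstructs the obvious ways of defining $\Lambda$, because a smooth rational point on a curve brings infinitely many others with it. We therefore store $\Lambda$ in the \emph{absence} of points on certain curves (Section \ref{sec:curves}). Section \ref{sec:sentence} describes the sentence, and Section \ref{sec:models} chooses the axioms to be checked and builds a model. In Section \ref{sec:complete} we prove completeness. The main point there is that finitely many values of $\Lambda$ commit us to only finitely much computation. Parts (B) and (C) are proved in Section \ref{sec:val}.

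\subsection{Preliminaries and known results}\label{sub:known}

A field is \emph{finitely undecidable} if every finite part of its theory has an undecidable set of consequences. This excludes {\bf(fa)}. Ziegler \cite{Z} proved that $\mathbb{C}$, $\mathbb{R}$ and $\Q_p$ are finitely undecidable; see also \cite{SV}. Tyrrell proved the same for fields of characteristic zero with a definable nontrivial henselian valuation \cite{T1}, and for PAC and PRC fields \cite{T2}. He records in \cite{T1} Kaplan's question whether any infinite field has {\bf(fa)}. Part (A) says that this can happen even for a large field, and even for one whose proper finite extensions are all finitely undecidable.

Our geometric arguments build on the curve-excluding fields of Johnson and Ye \cite{JY}. From there we take the use of degree bounds to axiomatize existential closedness, and the use of Weil restriction to control finite extensions. Simulating a machine by local rules on a grid, inside a finitely axiomatized theory, goes back to Hanf \cite{H} and Peretyat'kin \cite{Pe}. The fields in (B) are modelled on F.\,K.~Schmidt's valued fields with inseparable completion. The proof of (C) is a variant of the construction in \cite{PZ}.

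For valuation theory we refer to \cite{EP}. A field is \emph{large} if every smooth curve over it with a rational point has infinitely many.

\begin{fact}[\cite{Pop}, \cite{JWY}]\label{fact:large}
A field is large if and only if it has an elementary extension which is the fraction field of a henselian local domain that is not a field.
\end{fact}

\begin{fact}[de Franchis--Severi, see \cite{HS}]\label{fact:dF}
An irreducible variety over an algebraically closed field of characteristic zero has, up to isomorphism of the target, only finitely many dominant rational maps to curves of genus at least $2$.
\end{fact}

Let $V$ be irreducible over an algebraically closed field $k$ of characteristic zero, and let $\Omega\supseteq k$ be algebraically closed. Fact \ref{fact:dF} has three standard consequences. A curve of genus at least $2$ dominated by $V_\Omega$ descends to $k$. A nonconstant map from $V_\Omega$ to such a curve over $k$ is defined over $k$. Hence a map from a product of varieties to such a curve factors through one of the projections.

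\section{Curves without points}\label{sec:curves}

Fix an integer $m$, to be specified in \S\ref{sub:axioms}, and an even integer $d>m$. Choose a monic irreducible $s\in\Z[Y]$ of degree $d+6$ whose set $S$ of roots satisfies:
\begin{equation}\tag{$*$}
\text{no M\"obius transformation but the identity maps five points of $S$ into $S$.}
\end{equation}
This is a Zariski open condition. It holds for algebraically independent roots, by comparing cross-ratios. So $s$ exists by Hilbert's irreducibility theorem.

A \emph{parameter} over a field $F$ is a tuple $\pi=(c,w,a)\in F\times F\times F^m$ such that $c\neq0$ and $s\,g_\pi$ has no multiple roots, where
\[g_\pi=Y^d+a_mY^m+\dots+a_1Y+w.\]
We call $a$ the \emph{code} of $\pi$. Let $C_\pi$ be the smooth projective model of $Z^2=c\,s(Y)g_\pi(Y)$. Its rational points are given by the solutions of this equation and by the square roots of $c$. We use the $\Lr$-formulas
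\[\No(\pi):\ \text{`$\pi$ is a parameter and $C_\pi$ has no point'},\qquad \rho(a):\ \exists c\,\exists w\ \No(c,w,a).\]
Note that $\neg\No$ is existential.

\begin{lemma}\label{lem:rigid}
Let $F\supseteq\Q$ be a field in which $\Q$ is algebraically closed.
\begin{enumerate}
\item A nonconstant morphism $C_\pi\to C_{\pi'}$ over $F$ is an isomorphism, and if one exists then $\pi$ and $\pi'$ have the same code.
\item No $C_\pi$ gains points in a purely transcendental extension of $F$.
\item If $a\in F^m$ and $c,w$ are algebraically independent over $F$, then $\No(c,w,a)$ holds in $F(c,w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The curves all have the same genus, which is at least $2$. This gives (2) and the first half of (1). An isomorphism induces a M\"obius transformation between the branch sets, which maps at least six points of $S$ into $S$. By $(*)$ we get $g_\pi=g_{\pi'}$.

In (3), $g_\pi$ is irreducible over $F(w)$ and its roots are transcendental over $F$. So $\pi$ is a parameter and $sg_\pi$ has no root in $F(w)$. Over the rational function field $F(w)(\sqrt c)$ the curve becomes isomorphic to one defined over $F(w)$. Thus any $F(c,w)$-point has $Y\in F(w)\cup\{\infty\}$. Then $c$ would be a square times an element of $F(w)$, which is false.
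\end{proof}

Every finitely generated regular extension $F_1\neq F$ of a field $F\supseteq\Q$ can be written as
\begin{equation}\label{eq:pres}
F_1=F(X_1,\dots,X_\nu)[T]/(f),
\end{equation}
with $f\in F[X,T]$ absolutely irreducible and monic in $T$. An element of $F_1$ has \emph{complexity at most $B$} if it is a polynomial in $X,T$ divided by a nonzero polynomial in $X$, both of degree at most $B$.

\begin{lemma}\label{lem:bound}
There is a computable function $B(\nu,D)$ with the following property. If $\deg f\le D$ and $\pi$ is a parameter over $F_1$ with entries of complexity at most $D$, then every point of $C_\pi(F_1)$ has complexity at most $B(\nu,D)$.
\end{lemma}
\begin{proof}
Restrict $X$ to a generic line. By Bertini's theorem this embeds $F_1$ in the function field of an irreducible curve over an algebraically closed field. Its genus $\gamma$ and the degrees of the entries of $\pi$ on it are at most $D^2$.

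Conversely, a bound on the degree of $y\in F_1$ on this curve computably bounds the complexity of $y$. Indeed, the coefficients of $y$ in the basis $(T^j)$ are obtained from the traces of the $yT^j$ by Cramer's rule, and a rational function of $X$ has the same degree as its restriction to a generic line. This already handles square roots of $c$.

Let $(y,z)$ be an affine point, with $y$ of degree $\delta>0$, and let $\sigma\in S$. Consider a place at which $y$ takes the value $\sigma$, the entries of $\pi$ are integral, and $c$ and $g_\pi(\sigma)$ are units. There $y-\sigma$ has even order. As $g_\pi(\sigma)\neq0$, the number of places violating the last two conditions is at most some computable $\epsilon$. So the fibre of $y$ over $\sigma$ has at most $\epsilon+\delta/2$ points. By Riemann--Hurwitz,
\[2\gamma-2\ \ge\ -2\delta+(d+6)(\delta/2-\epsilon).\]
This bounds the degree of $y$, and hence that of $z$.
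\end{proof}

\section{The sentence}\label{sec:sentence}

In this section we attach a sentence $\Phi$ to any computably enumerable set of tests, in the sense below. The set will be chosen in \S\ref{sub:tests}.

\subsection{Tests and the machine}\label{sub:machine}

A \emph{test} is a sentence $\forall u\,\exists v\,\theta$ in which $\theta$ is a conjunction of equations $x+y=z$, $xy=z$, $x=1$ and of \emph{atoms} $\No(v_i,\dots,v_{i+m+1})$.

Provided that some tuple satisfies $\No$, every $\forall\exists$-sentence in $\Lr\cup\{\No\}$ is effectively equivalent to a test. To see this, replace inequations and occurrences of $\neg\No$ by their existential forms. Move each remaining occurrence of $\No$ to a fresh block of variables outside all disjunctions, leaving equations in its place. Then remove the disjunctions by multiplying equations.

From a computably enumerable set of tests we obtain, by waiting and padding, a computable sequence $(\tau_n)_{n\geq0}$ consisting of these tests and trivial ones. We arrange that $\tau_n$ has variables $u_1,\dots,u_n,v_1,\dots,v_n$ and at most $n/8$ atoms.

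Suppose that a field has unary functions $\hd$ and $\tl$. We read an element $l$ as the list with entries $\hd(l),\hd(\tl l),\dots$, whose length is the least $n$ with $\tl^nl=0$, if there is one. A \emph{state} of our machine is a tuple of field elements. It consists of a mode, which is one of finitely many positive integers, an input $l$, a witness $l'$, a pointer, three registers and some counters. The machine works as follows.
\begin{enumerate}
\item The \emph{idle} state may step to itself, or to the \emph{initial} state with any input $l$. No other state steps to an idle or initial state.
\item From the initial state, the pointer runs along $l$ until it reaches $0$. Each advance increases a counter by $1$ and requires the new value to be nonzero.
\item If the pointer reaches $0$ after $n$ advances, the next step sets $l'$ to an arbitrary element. This step is the \emph{choice}.
\item Using its counters, the machine computes $\tau_n$. It checks each conjunct once, taking $u$ from $l$ and $v$ from $l'$. For an equation, it fetches the entries into the registers. For an atom, it moves the pointer to the start of the block and makes one \emph{asserting step}, which requires $\No$ of the next $m+2$ entries. The mode reached by an asserting step is not an asserting mode.
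\item A state in which a requirement fails has no successor. After the last check, the machine enters an \emph{accepting} state, which steps only to itself.
\end{enumerate}
The counters are only incremented, decremented and tested for zero. A fixed number of counters suffices for all computable functions, so states have a length $b$ independent of $m$ and of the tests. The step relation is given by one formula, which involves ring equations and inequations, boundedly many values of $\hd$ and $\tl$, and the asserted atom. The zero tuple is not in any mode, and we call it \emph{off}.

\subsection{The axioms}\label{sub:axioms}

Put $r=b+9$ and $m=r+1$. We write the entries of a function $\Lambda:K\to K^r$ as
\[\Lambda(x)=(\hd x,\ \tl x,\ \varepsilon(x),\ Ex,\ Ux,\ \xi(x),\ \eta(x),\ \alpha(x),\ \beta(x),\ \st(x)),\]
and call $\Lambda(x)$ the \emph{record} of $x$. Let $\Phi$ be the conjunction of the following.
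\begin{enumerate}
\item[$(\Phi1)$] $K$ is a field in which $2$, the modes and their differences are nonzero, and $\rho$ defines the graph of a function $\Lambda:K\to K^r$.
\item[$(\Phi2)$] For all $a,l$ there is $x\neq0$ with $\hd x=a$ and $\tl x=l$.
\item[$(\Phi3)$] Either $\varepsilon(x)=1$, and we call $x$ a \emph{cell}, or all entries of $\Lambda(x)$ after the first two are zero. The maps $E$ and $U$ are commuting permutations of the cells, which add $(1,0)$ and $(0,1)$ respectively to $(\xi,\eta)$.
\item[$(\Phi4)$] For each cell $x$ we have $\alpha(Ex)=\alpha(x)$ and $\beta(EUx)=\beta(x)$. The pairs $(\alpha(x),\alpha(Ux))$ and $(\beta(x),\beta(Ex))$ lie in $\{(-1,-1),(-1,0),(0,1),(1,1)\}$.
\item[$(\Phi5)$] For each cell $x$ we have $\st(Ux)=\st(x)$, and moreover:
\begin{itemize}
\item if $\beta(x)=0$, then $\st(x)$ is not off;
\item if $\alpha(x)=0$ and neither $\st(x)$ nor $\st(Ex)$ is off, then $\st(x)$ steps to $\st(Ex)$;
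\item if $\alpha(x)=\beta(x)=0$, then $\st(x)$ is initial.
\end{itemize}
\item[$(\Phi6)$] For each $l$ there is a cell with $\alpha=\beta=0$ whose state has input $l$.
\end{enumerate}
Through $\rho$ and $\No$, this is an $\Lr$-sentence.

\begin{lemma}\label{lem:tests}
Every model of $\Phi$ has characteristic zero and satisfies every $\tau_n$.
\end{lemma}
\begin{proof}
By $(\Phi2)$, any $u_1,\dots,u_n$ are the entries of a list $l$ of length $n$. Let $x$ be the cell given by $(\Phi6)$. For $i\ge0$ we have $\alpha(E^ix)=0$ and $\beta(U^iE^ix)=0$. By $(\Phi5)$, the states of the cells $E^ix$ form an infinite run, so no requirement fails. Taking $n$ prime shows that the characteristic is zero. The counters therefore behave as natural numbers, and the run verifies $\tau_n$ at $u$.
\end{proof}

In characteristic zero, $(\Phi3)$ implies that $E$ and $U$ generate a free action of $\Z^2$. We call the orbits \emph{sheets}, and draw $E$ horizontally. States are constant on columns. On a sheet, $\alpha$ is either a nonzero constant or vanishes on exactly one row, the \emph{axis}. Likewise $\beta$ is either a nonzero constant or vanishes on exactly one \emph{diagonal}.

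A sheet with both lines is \emph{real}, and we put its origin at their crossing. Its negative columns are idle and its other columns carry a run. In a sheet without a diagonal, any column may be switched off without violating $(\Phi5)$.

\section{Building models}\label{sec:models}

\subsection{Premodels and patches}

\begin{definition}
A \emph{premodel} is a field $F\supseteq\Q$ in which $\Q$ is algebraically closed, together with a function $\Lambda$ and a set $\Pc$ of \emph{protected} parameters, subject to the following.
\begin{enumerate}
\item[(P1)] $\Lambda$ satisfies $(\Phi3)$--$(\Phi5)$, where all asserted atoms must be protected. As an exception, a real sheet may be \emph{pending}: its run stops at some column before making the choice, and the later states are undefined.
\item[(P2)] If $\pi\in\Pc$, then $C_\pi(F)=\emptyset$, and the code of $\pi$ is $(x,\Lambda(x))$ for some $x$ with fully defined record.
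\item[(P3)] $\Lambda$ vanishes on $\Q$, and $C_\pi(F)\neq\emptyset$ for every parameter $\pi$ over $\Q$.
\end{enumerate}
An \emph{extension} of premodels extends the field, $\Lambda$ and $\Pc$.
\end{definition}

The union of a chain of premodels is a premodel. Premodels exist: take a regular extension of $\Q$ in which all $C_\pi$ over $\Q$ have points, with $\Lambda=0$ and $\Pc=\emptyset$.

A \emph{new sheet} over a field $F_1$ is a labelling of $\Z^2$ by signs $\alpha,\beta$ as in $(\Phi4)$, by coordinates $(\xi_0+i,\eta_0+j)$, and by one state in each column. We require it to be given by finitely much data, as follows.
\begin{itemize}
\item If there is no axis, almost all columns are idle.
\item If there is an axis but no diagonal, almost all columns are off.
\item If the sheet is real, it is pending or its run reaches an accepting state.
\end{itemize}

\begin{definition}
A \emph{patch} for a field extension $F_1/F$ consists of
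\begin{enumerate}
\item[(a)] a finite set $\Sigma$ of parameters over $F_1$,
\item[(b)] values of $\hd$ and $\tl$ in $F_1$ for finitely many elements of $F_1\setminus F$,
\item[(c)] finitely many new sheets, in which finitely many positions are \emph{occupied} by distinct elements of $F_1\setminus F$, and
\item[(d)] finitely many tuples in $F^m$, called \emph{old records}.
\end{enumerate}
The new sheets must satisfy $(\Phi5)$ wherever their states are defined. All values of $\hd$ and $\tl$ used in their steps must be supplied by (b) or (d), and all asserted atoms must lie in $\Sigma$.

The code $(x,a')$ of each $\pi\in\Sigma$ must be an old record, or else be prescribed by the patch. The latter means that $x\notin F$, that (b) gives the first two entries of $a'$, and that one of the following holds:
\begin{itemize}
\item $x$ occupies no position, and the other entries of $a'$ are zero;
\item $x$ occupies a position whose right and upper neighbours are occupied, and the other entries of $a'$ are those read off from the sheet.
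\end{itemize}

If $F$ is a premodel, the patch \emph{fits} if all old records are of the form $(x,\Lambda(x))$. It is \emph{safe} if $C_\pi(F_1)=\emptyset$ for all $\pi\in\Pc\cup\Sigma$.
\end{definition}

\begin{lemma}\label{lem:glue}
Let $F$ be a premodel and $F_1/F$ regular, with a patch that fits and is safe. Then some purely transcendental extension of $F_1$ is a premodel extending $F$, which has the data of the patch and protects $\Sigma$.
\end{lemma}
\begin{proof}
Fill the unoccupied positions with new independent transcendentals. Set all unspecified entries of records of new elements to zero, leaving pending states undefined. Protect $\Pc\cup\Sigma$. Condition (P2) holds by Lemma \ref{lem:rigid}(2), and (P1) and (P3) are clear.
\end{proof}

\begin{lemma}\label{lem:tasks}
Given a premodel $F$, each of the following can be achieved in an extension.
\begin{enumerate}
\item A given parameter is \emph{decided}: it is protected, or its curve has a point.
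\item A given fully defined $(x,\Lambda(x))$ is the code of a protected parameter.
\item A given instance of $(\Phi2)$ or $(\Phi6)$ holds.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), if $C_\pi$ is isomorphic to a protected curve, we protect $\pi$. Otherwise the empty patch for $F(C_\pi)/F$ is safe. Both steps are justified by Lemma \ref{lem:rigid}(1). For (2), use $F(c,w)$ and Lemma \ref{lem:rigid}(3). For (3), adjoin a transcendental, and give it the required head and tail, or let it occupy the origin of a pending sheet.
\end{proof}

\subsection{The choice of tests}\label{sub:tests}

We take the following sentences, written as tests.
\begin{enumerate}
\item[(T1)] $\forall u\ h(u)\neq0$, for each irreducible $h\in\Q[X]$ of degree greater than $1$.
\item[(T2)] $\forall c,w,a'\ (\No(c,w,q,a')\to a'=0)$, for each $q\in\Q$.
\item[(T3)] `$C_\pi$ has a point', for each parameter $\pi$ over $\Q$.
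\item[(T4)] One sentence for each \emph{shape}, as follows.
\end{enumerate}
A shape consists of integers $\nu,D$ and the finite combinatorial type of a patch. Consider tuples $u$ which list the coefficients of
\begin{itemize}
\item a polynomial $f$ as in \eqref{eq:pres}, of degree at most $D$,
\item a patch of this type for $F_1/F$, with data of complexity at most $D$, and
\item a nonzero $h\in F[X]$, of degree at most $D$, divisible by all their denominators.
\end{itemize}
Being such a tuple is a first-order condition in algebraically closed fields of characteristic zero. So it is expressed by a quantifier-free formula $\chi(u)$, computable from the shape and the machine. Our sentence says: for all $u$, if $\chi(u)$ holds and the old records satisfy $\rho$, then one of the following holds.
\begin{enumerate}
\item[(I)] There is a zero $P$ of $f$ with $h(P)\neq0$ and $\No(\pi(P))$ for all $\pi\in\Sigma$.
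\item[(II)] For some $\pi\in\Sigma$, the curve $C_\pi$ has an $F_1$-point of complexity at most $B(\nu,D)$.
\item[(III)] For some $\pi$ over the base field with $\No(\pi)$, the curve $C_\pi$ has an $F_1$-point of complexity at most $B(\nu,D)$.
\end{enumerate}
This is an $\forall\exists$-sentence in $\Lr\cup\{\No\}$, the witnesses for $\rho$ being universally quantified.

These tests depend on the machine, which in turn depends on a set of tests. Given an index of a computably enumerable set of tests, we can compute the machine, and from it an index for (T1)--(T4). By Kleene's recursion theorem, there is a set of tests which reproduces itself in this way. From now on, $(\tau_n)$ and $\Phi$ are those attached to this set.

\subsection{Existence of models}

\begin{lemma}\label{lem:sound}
Let $F$ be a premodel, let $\tau_n$ be $\forall u\,\exists v\,\theta$, and let $u\in F^n$. Then some extension of $F$ contains a solution $v$ of $\theta(u,v)$ whose atoms are protected.
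\end{lemma}
\begin{proof}
By Lemma \ref{lem:tasks} we may assume that $\Pc\neq\emptyset$, and that the parameters occurring in the hypothesis of the test are decided. We may then argue with the original form of the sentence, reading $\No$ as `protected'.

For (T1)--(T3), the claim follows from the definition of a premodel. For (T4), we may assume that the hypothesis holds, so the patch fits by (P2). If the patch is not safe, Lemma \ref{lem:bound} gives (II) or (III). If it is safe, apply Lemma \ref{lem:glue}. The generic point $(X,T)$ then witnesses (I).
\end{proof}

\begin{proposition}\label{prp:exist}
Every premodel extends to a model of $\Phi$ in which all protected parameters satisfy $\No$.
\end{proposition}
\begin{proof}
Any pending run can be continued in an extension. If the next step is not the choice, it is determined, and its requirement holds in characteristic zero. If it is the choice, then the input is a list $u$ of some length $n$. Take $v$ from Lemma \ref{lem:sound}, and make it into a list $l'$ by Lemma \ref{lem:tasks}(3). Neither lemma changes the pending run. With this $l'$ the machine accepts, and we fill in all remaining columns.

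Now form a chain in which all pending runs are continued and all tasks of Lemma \ref{lem:tasks} are eventually carried out. In the union every record is defined, $\No$ holds exactly of the protected parameters, and $\rho$ defines the graph of $\Lambda$. So $\Phi$ holds.
\end{proof}

\section{Completeness}\label{sec:complete}

By Lemma \ref{lem:tests} and (T1)--(T3), each model $K$ of $\Phi$ is a premodel, with $\Pc$ the set defined by $\No$.

\subsection{`Safe' implies `realised'}

\begin{lemma}\label{lem:real}
Let $K\models\Phi$, and let $F_1/K$ be finitely generated and regular, with a patch that fits and is safe. Let $A\subseteq F_1$ be a finitely generated $K$-algebra containing the entries of $\Sigma$. Then there is a $K$-homomorphism $A\to K$ which maps every $\pi\in\Sigma$ to a tuple satisfying $\No$.
\end{lemma}
\begin{proof}
We may assume $F_1\neq K$. Choose $h$ with $A\subseteq K[X,T,h^{-1}]/(f)$, and apply (T4). Safety excludes (II) and (III), so (I) holds.
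\end{proof}

\begin{corollary}\label{cor:large}
Every $K\models\Phi$ is large, and its proper finite extensions are PAC.
\end{corollary}
\begin{proof}
Let $V$ be a geometrically integral $K$-variety with no nonconstant rational map to a protected curve. Then the empty patch for $K(V)/K$ is safe, so $V(K)$ is Zariski dense by Lemma \ref{lem:real}.

This applies to a smooth curve with a $K$-point, since any rational map to a projective curve is defined at that point. So $K$ is large.

It also applies to the Weil restriction of a geometrically integral affine variety $V'$ over a proper finite extension $K'$. Over $K^{\alg}$ this is a product of at least two factors, permuted transitively by the Galois group. A nonconstant map to $C_\pi$ factors through exactly one of them, so it cannot be defined over $K$. Thus $V'(K')\neq\emptyset$.
\end{proof}

\subsection{Model completeness}

Let $K\subseteq K'$ be models of $\Phi$, and assume that the inclusion preserves $\No$. Then the function $\Lambda$ of $K'$ extends that of $K$. Also $K'/K$ is regular, because by Corollary \ref{cor:large} the protected curves of $K$ have points in all proper finite extensions.

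\begin{proposition}\label{prp:trim}
Let $\Sigma_0$ be a finite set of tuples satisfying $\No$ in $K'$. Then there is a patch for $K'/K$ which fits and is safe, with $\Sigma\supseteq\Sigma_0$.
\end{proposition}
\begin{proof}
Let $\Sigma$ be any finite set of tuples satisfying $\No$ in $K'$. A \emph{key} of $\Sigma$ is a cell $x\notin K$ which is the first entry of the code of a member of $\Sigma$. Join each key $x$ to $Ex$ and to $Ux$. This gives a finite graph. None of its vertices lies in $K$, as the cells of $K$ are closed under $E^{\pm1}$ and $U^{\pm1}$.

Each connected component $G$ lies in one sheet of $K'$. We attach to $G$ a new sheet: take a copy of that sheet, let the vertices of $G$ occupy their positions, and trim it as follows. A \emph{key column} is one which contains a key of $G$.

\smallskip\noindent{\bf Case 1}: $G$ does not meet an axis. Then $\alpha$ is constant on $G$. Give $\alpha$ this value everywhere, keep the states of the key columns, and make all other columns idle.

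\smallskip\noindent{\bf Case 2}: $G$ meets an axis, but no diagonal. Then $\beta$ is constant on $G$. Give $\beta$ this value everywhere, keep the states of the key columns, and switch off all other columns.

\smallskip\noindent{\bf Case 3}: $G$ meets both lines. Let $M$ be the maximum of $0$ and the last key column. If the run has made its choice by column $M$, keep all states; such a run accepts after finitely many steps. Otherwise keep the states up to column $M$, and leave the sheet pending.

\smallskip
In each case $(\Phi4)$ and $(\Phi5)$ hold, and the labels of the keys are unchanged. Let $\Delta(G)$ be the set of atoms asserted by the steps which survive on the axis of the new sheet. These satisfy $\No$ in $K'$.

We claim that $|\Delta(G)|\le k/2$, where $k$ is the number of keys in $G$. In Case 1 there is no axis. In Case 2, a surviving step joins two key columns, and two asserting steps have no column in common. In Case 3, $\Delta(G)$ is empty unless the choice is made by column $M$. Suppose that it is, for an input of length $n$, so that $n\le M$. The graph $G$ has at most $2k$ edges, and it contains a point of the axis and a point $(i,i)$ of the diagonal. Hence $|i|\le2k$ and $M\le4k$. So $|\Delta(G)|\le n/8\le k/2$, which proves the claim.

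Let $\Delta(\Sigma)$ be the union of the sets $\Delta(G)$. Then $|\Delta(\Sigma)|\le|\Sigma|/2$. Moreover $\Delta$ is monotone: when a component grows, an asserting step which survived before still survives. Therefore the sets
\[\Sigma_{j+1}=\Sigma_0\cup\Delta(\Sigma_j)\]
increase and have size at most $2|\Sigma_0|$. They stabilize at some $\Sigma\supseteq\Sigma_0$ with $\Delta(\Sigma)\subseteq\Sigma$.

Take this $\Sigma$ and the new sheets of its components. Consider the first entries of its codes, and the finitely many elements at which surviving steps use $\hd$ or $\tl$. For those outside $K$, put the values of $\hd$ and $\tl$ from $K'$ into (b). For those in $K$, put their records into (d). The result is a patch, and it fits. It is safe because all parameters in $\Pc\cup\Sigma$ satisfy $\No$ in $K'$.
\end{proof}

\begin{corollary}\label{cor:mc}
$\Phi$ is model complete in the language $\Lr\cup\{\No\}$.
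\end{corollary}
\begin{proof}
We use Robinson's test. Let $K\subseteq K'$ be as above. It suffices to consider a system of polynomial equations and positive instances of $\No$ over $K$, with a solution $x$ in $K'$. Apply Proposition \ref{prp:trim} to the tuples at which these instances are evaluated. Let $F_1\subseteq K'$ be generated over $K$ by $x$ and the data of the patch. Then Lemma \ref{lem:real} maps $x$ to a solution in $K$.
\end{proof}

\subsection{The full picture for local domains}

\begin{lemma}\label{lem:jep}
If $K_1,K_2\models\Phi$, then $F=\mathrm{Frac}(K_1\otimes_\Q K_2)$ is a premodel extending both.
\end{lemma}
\begin{proof}
The two functions $\Lambda$ agree on $K_1\cap K_2=\Q$. Extend their union by zero, and protect the parameters protected in either field. Only (P2) needs proof.

Suppose that $\pi=(c,w,a)$ is protected in $K_1$, and that $C_\pi$ has a point in $K_1(V)$, where $V$ is a $\Q$-variety with $\Q(V)\subseteq K_2$. This point $(y,z)$ is nonconstant. By Fact \ref{fact:dF}, $C_\pi$ is geometrically isomorphic to a curve over $\Q^{\alg}$. As its branch set contains $S$, all branch points are algebraic. Hence $w$ and $a$ are rational.

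By Fact \ref{fact:dF} again, $y$ lies in $\Q^{\alg}(V)\cap K_1(V)=\Q(V)$, and $s(y)g_\pi(y)$ is a square in $\Q^{\alg}(V)$. So this element is a square in $\Q(V)$ times some $c_0\in\Q^\times$. Then $cc_0$ is a square in $K_1(V)$, and hence in $K_1$. Thus $C_\pi\cong C_{(c_0,w,a)}$, which has a $K_1$-point by (T3). This is a contradiction. The case of $K_2$ is symmetric.
\end{proof}

\begin{proof}[Proof of part (A) of Theorem \ref{thm:main}]
By Proposition \ref{prp:exist}, $\Phi$ has a model. By Lemma \ref{lem:jep} and Proposition \ref{prp:exist}, any two models embed in a third, preserving $\No$. These embeddings are elementary by Corollary \ref{cor:mc}. So $\Phi$ axiomatizes a complete theory, which is therefore decidable.

By Corollary \ref{cor:large}, its models are large and their proper finite extensions are PAC. By Fact \ref{fact:large}, one of them is the fraction field of a henselian local domain which is not a field.
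\end{proof}

\section{Henselian valuations}\label{sec:val}

\subsection{Positive characteristic}

Let $L=\mathbb{F}_p((t))$ and $\partial=d/dt$. We construct a dense subfield in which $\partial$ encodes the evaluation of polynomials.

Choose elements $y_n,z_{n,j}\in L$, for $n\ge0$ and $1\le j\le4$, algebraically independent over $\mathbb{F}_p(t)$. Put $Y_n=y_n^p$, and let $K_0$ be the separable closure of $\mathbb{F}_p(t)$ in $L$. Given $K_n$ and an element $b_n\in K_n^p\setminus\{0,1\}$, put
\[(e_{n,1},\dots,e_{n,4})=\big(Y_n,\ Y_n^{-2},\ (Y_n-1)^{-3},\ (Y_n-b_n)^{-4}\big),\qquad x_{n,j}=te_{n,j}+z_{n,j}^p.\]
The $e_{n,j}$ are $p$-th powers in $L$, so $\partial x_{n,j}=e_{n,j}$. Let $K_{n+1}$ be the separable closure of $K_n(x_{n,1},\dots,x_{n,4})$ in $L$, and let $K=\bigcup_nK_n$.

The field $K$ is countable, dense in $L$, and henselian with valuation ring $\mathcal{O}=K\cap\mathbb{F}_p[[t]]$. For a prime $\ell\neq p$, this ring is defined by `$1+tx^\ell$ is an $\ell$-th power'.

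\begin{lemma}\label{lem:code}
The set $P=\{b_n\mid n\geq0\}$ is definable in $K$ with the parameter $t$.
\end{lemma}
\begin{proof}
If $x\in K$ is close to $\sum_{i<p}t^ix_i^p$, then $\partial x$ is close to $\sum_i it^{i-1}x_i^p$. By density, there are arbitrarily good such approximations with all $x_i\in K$. So polynomial equations between elements of $K$ and their derivatives are definable, as limits. It thus suffices to show that $b\in K\setminus\{0,1\}$ lies in $P$ if and only if there is $e\in\partial K\setminus K$ such that
\[e^{-2},\ (e-1)^{-3},\ (e-b)^{-4}\in\partial K.\]

By induction on $n$, the elements $t$, $x_{n,j}$, $Y_n$ are algebraically independent. So the $Y_n$ are algebraically independent over $K$. In particular, $e=Y_n$ works for $b=b_n$.

Conversely, let $e$ be given. As $K$ is separably algebraic over the field generated by $t$ and the $x_{n,j}$, we have
\[\partial K\subseteq W:=K+\sum_{n,j}Ke_{n,j}.\]
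Each element of $W$ is a sum of rational functions in single variables $Y_n$. If $e$ involved two of these variables, then $e^{-2}$ would have an irreducible polar divisor involving more than one, and so would not lie in $W$. Hence $e\in K(Y_n)$ for some $n$.

The polar divisor of any element of $W\cap K(Y_n)$ is at most $[\infty]+2[0]+3[1]+4[b_n]$. Therefore
\[e^*\big([\infty]+2[0]+3[1]+4[b]\big)\ \le\ [\infty]+2[0]+3[1]+4[b_n].\]
So $e$ has degree $1$ and equality holds. Then $e$ fixes $\infty$, $0$ and $1$, and $b=b_n$.
\end{proof}

\begin{proof}[Proof of part (B) of Theorem \ref{thm:main}]
The map $\langle a,l\rangle=t+(a^p+tl^p)^p$ is injective and avoids $\mathbb{F}_p$. Code the empty list by $0$, and a list $(a_0,a_1,\dots,a_n)$ by $\langle a_0,l\rangle$, where $l$ codes $(a_1,\dots,a_n)$. Let $\mathfrak{m}$ be the maximal ideal of $\mathcal{O}$. By bookkeeping, choose the $b_n$ so that $P$ consists exactly of
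\begin{itemize}
\item the $\langle0,l\rangle^p$, where $l$ codes a list of elements of $\mathfrak{m}$, and
\item the $\langle1,\langle l,\langle x,y\rangle\rangle\rangle^p$, where $l$ codes a list $(a_i)$ in $K$, $x\in K$ and $y=\sum_ia_ix^i$.
\end{itemize}
Write $I(l)$ and $V(l,x,y)$ for the two corresponding relations. They are definable by Lemma \ref{lem:code}.

Let $\varphi$ say that the structure is a field of characteristic $p$, and that for some $t$ the formulas for $\mathcal{O}$, $I$ and $V$ satisfy the following.
\begin{enumerate}
\item $\mathcal{O}$ is a nontrivial valuation ring, with maximal ideal $\mathfrak{m}$.
\item $I(0)$ holds, and $I(l)$ implies $I(\langle a,l\rangle)$ for all $a\in\mathfrak{m}$.
\item $V(0,x,y)$ implies $y=0$.
\item $V(\langle a,l\rangle,x,y)$ implies that $y=a+xy'$ for some $y'$ with $V(l,x,y')$.
\item If $I(l)$, then there are $x,y$ with $V(l,x,y)$ and $1+x+x^2y=0$.
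\end{enumerate}
Then $K\models\varphi$, where (5) is Hensel's Lemma. In any model of $\varphi$, induction on the degree shows that every polynomial $1+X+a_0X^2+\dots+a_nX^{n+2}$ with all $a_i\in\mathfrak{m}$ has a root. Passing to reciprocal polynomials, this is a criterion for $\mathcal{O}$ to be henselian \cite[Theorem 4.1.3]{EP}.
\end{proof}

\subsection{Characteristic zero}

\begin{proof}[Proof of part (C) of Theorem \ref{thm:main}]
Suppose that $\varphi$ has a model of characteristic zero and that all its models are $t$-henselian. Then $\varphi$ holds in an $\aleph_1$-saturated nontrivially valued henselian field of characteristic zero. After coarsening, we may assume that the residue field $k$ has characteristic zero and the value group $\Gamma$ is still nontrivial. Let $F=k(x^\Gamma)$ with its monomial valuation $v$, and let $H\subseteq F^{\alg}$ be a henselization.

Extend some nonzero $\gamma\in\Gamma$ to a maximal $\Q$-independent subset. The corresponding monomials generate a rational function field over $k$. Extend its $(x^\gamma-1)$-adic and $(x^\gamma-2)$-adic valuations to valuations $w_1,w_2$ of $F^{\alg}$. As $F$ is obtained by adjoining roots of units, both have value group $\Z$ on $F$. They are independent.

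For a prime $q$, let $D_i$ be the Sylow $q$-subgroup of the inertia group of $w_i$ over $F$. Let $F_q$ be the set of elements of $H$ fixed by $D_1$ and $D_2$. A pro-$q$ group acts trivially on a set of fewer than $q$ elements. So every element of $H$ of degree less than $q$ over $F_q$ lies in $F_q$.

It follows that a nonprincipal ultraproduct of the $(F_q,v)$ is henselian. Its residue field and value group are elementarily equivalent to $k$ and $\Gamma$. By the Ax--Kochen/Ershov principle it satisfies $\varphi$, and hence so does some $F_q$.

This $F_q$ is $t$-henselian. So a saturated elementary extension of $(F_q,w_1,w_2)$ has a nontrivial henselian valuation \cite{PZ}, which is independent of at least one $w_i$. By F.\,K.~Schmidt's theorem \cite[Theorem 4.4.1]{EP}, its henselization at that $w_i$ is algebraically closed. But $\Z\subseteq w_iF_q\subseteq\Z_{(q)}$, so the value group is not $q$-divisible. This contradiction completes the proof.
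\end{proof}

\begin{thebibliography}{JWY25}

\bibitem[AJ18]{AJ} S.~Anscombe and F.~Jahnke. Henselianity in the language of rings. \emph{Ann. Pure Appl. Logic} 169 (2018). arXiv:1512.04588.

\bibitem[EP05]{EP} A.~J. Engler and A.~Prestel. \emph{Valued fields}. Springer, 2005.

\bibitem[Han65]{H} W.~Hanf. Model-theoretic methods in the study of elementary logic. In \emph{The theory of models}, North-Holland, 1965.

\bibitem[HS83]{HS} A.~Howard and A.~J. Sommese. On the theorem of de Franchis. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) 10 (1983).

\bibitem[JWY25]{JWY} W.~Johnson, E.~Walsberg and J.~Ye. Large implies henselian. Preprint, 2025.

\bibitem[JY23]{JY} W.~Johnson and J.~Ye. Curve-excluding fields. arXiv:2303.06063.

\bibitem[Per97]{Pe} M.~G. Peretyat'kin. \emph{Finitely axiomatizable theories}. Consultants Bureau, 1997.

\bibitem[Pop10]{Pop} F.~Pop. Henselian implies large. \emph{Ann. of Math.} (2) 172 (2010).

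\bibitem[PZ78]{PZ} A.~Prestel and M.~Ziegler. Model-theoretic methods in the theory of topological fields. \emph{J. Reine Angew. Math.} 299/300 (1978), 318--341.

\bibitem[SV11]{SV} A.~Shlapentokh and C.~Videla. Definability and decidability in infinite algebraic extensions. arXiv:1105.2792.

\bibitem[Tyr22a]{T1} B.~Tyrrell. Finite undecidability in fields I: NIP fields. arXiv:2210.12729.

\bibitem[Tyr22b]{T2} B.~Tyrrell. Finite undecidability in fields II: PAC, PRC and P$p$C fields. arXiv:2212.12918.

\bibitem[Zie82]{Z} M.~Ziegler. Einige unentscheidbare K\"orpertheorien. \emph{Enseign. Math.} (2) 28 (1982).

\end{thebibliography}
\end{document}
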